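\documentclass[reprint,amsmath,amssymb,aps,pre]{revtex4-1}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Two-Dimensional Percolation Thresholds in Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Monte Carlo methods need time at least of order $\eps^{-2}$ to locate a percolation threshold to within $\eps$. We give a deterministic algorithm that does so in time $\eps^{-o(1)}$, both for continuum percolation of aligned squares and for site percolation on the square lattice. Specifically, $n$ bits of precision take time $2^{O(n^{11/12}\log n)}$. The error bound is proved, with no appeal to universality, conformal invariance or finite-size scaling. The algorithm is a real-space renormalization that replaces each region by a short weighted list of its configurations, while leaving the distribution of large-scale connections almost unchanged.
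\end{abstract}

\maketitle

\section{Introduction}

Ever since Gilbert proposed it in 1961, continuum percolation has been a standard model of random networks and disordered materials~\cite{gilbert,meester}. Its critical exponents are believed to be universal, but its thresholds are not, and for the familiar shapes none is known exactly. Each threshold has to be computed, so we would like to know how the cost grows with the precision. For Monte Carlo methods, every further decimal digit multiplies the cost by at least a hundred.

In this paper we show that this exponential growth can be avoided. Instead of sampling a large system, we coarse-grain it repeatedly. At each scale we keep only a short list of configurations for each region, and we prove that the lists need not grow from one scale to the next, even at criticality.

Our main model consists of axis-aligned open unit squares whose centers form a Poisson process in the plane. The intensity $\eta$ of this process is the filling factor. The threshold $\eta_c^\Box$ is the infimum of those $\eta$ for which overlapping squares form an infinite cluster. The same method applies to the site percolation threshold $p_c$ of $\Z^2$.

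\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given $n$, outputs an interval of length at most $2^{-n}$ containing $\eta_c^\Box$, and runs in time
\[
 2^{O(n^{11/12}\log n)} .
\]
The same holds for $p_c$. In particular, accuracy $\eps$ takes time $O(\eps^{-a})$ for every $a>0$.
\end{theorem}

\begin{table*}
\centering
\begin{tabular}{r|l|l|l}
 & method & time for accuracy $2^{-n}$ & error bound\\ \hline
previous & exhaustive finite-size criterion & $2^{2^{O(n)}}$ & proved\\
 & sampled finite-size criterion~\cite{bbw,riordan} & about $2^{8n/3}$ & confidence interval\\
 & wrapping probabilities~\cite{mm,xu} & at least $2^{2n}$ & statistical, assumes scaling\\
 & transfer matrices, lattices only~\cite{jacobsen,mertens} & no bound proved & extrapolated\\ \hline
this work & renormalization with lists & $2^{O(n^{11/12}\log n)}$ & proved
\end{tabular}
\caption{Methods for computing planar thresholds. The first row uses the system size given by Lemma~\ref{lem:window}. The second and third use the expected exponent $\nu=4/3$.}
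\label{tab:cost}
\end{table*}

Table~\ref{tab:cost} compares this with previous methods. The best estimate for aligned squares that we know of, $\eta_c^\Box=1.09884280(9)$, is due to Mertens and Moore~\cite{mm}, who adapted the union-find algorithm of Newman and Ziff~\cite{nz}. With $M$ trials on an $L\times L$ torus, their statistical error is about $M^{-1/2}L^{-3/4}$ and their time is about $ML^2$. Accuracy $\eps$ thus costs $\eps^{-2}L^{1/2}$, which is $\eps^{-24/11}$ if the finite-size error $L^{-11/4}$ is also to be at most $\eps$. Extrapolation permits a smaller $L$, as does the estimator that Xu, Wang, Hu and Deng applied to disks~\cite{xu}, but the factor $\eps^{-2}$ remains. The best estimates on the lattice, $p_c\approx0.59274605079$, come from extrapolating exact results for small systems~\cite{jacobsen,mertens}, and have no proven error bound.

On the rigorous side, Balister, Bollob\'as and Walters~\cite{bbw} showed with $99.99\%$ confidence that $1.098\le\eta_c^\Box\le1.0995$. Riordan and Walters~\cite{riordan} gave confidence intervals for lattices, and H\"aggstr\"om~\cite{haggstrom} proved that the threshold of $\Z^d$ is computable. We know of no earlier deterministic algorithm for either of our thresholds that is proved to run even in time polynomial in $1/\eps$.

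Our approach is closest in spirit to tensor network renormalization~\cite{levin,evenbly}, which has been made rigorous near the high-temperature fixed point~\cite{kennedy}. We need no fixed point, and our truncation keeps all weights nonnegative. The improvement is asymptotic: we have not implemented the algorithm, and we offer no new digits. Of the four shapes in~\cite{mm}, we treat only aligned squares.

In what follows, we first describe the algorithm and bound the error of each step. We then prove the percolation estimates that set its parameters, and add up the errors and the running time.

\section{The Algorithm}

As in~\cite{mm}, we sort the squares into bins. A square belongs to the \emph{site} $z\in\Z^2$ if its center lies in $z+[0,1)^2$. Squares at the same site always overlap. Squares at different sites can overlap only if the sites are adjacent, where adjacency includes diagonals. In that case, if some such pair overlaps, we call the \emph{bond} between the sites open.

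For site percolation we use the same Poisson process. A site is occupied if it holds a point, so that $p=1-\e^{-\eta}$, and a bond is open if it joins two occupied nearest neighbors. In either model we write $\eta_c\in(0,\infty)$ for the threshold of the open bonds. Distances are in the maximum norm, and $c$ and $C$ are positive constants that may change from line to line.

Divide a $5L\times5L$ square of sites into $25$ equal blocks. Let $A_L$ be the event that an open path inside the square joins the central block to one of the $16$ outer blocks. We will see that it suffices to estimate $P_\eta(A_L)$ to constant accuracy, for some $L=2^{O(n)}$ and for bounded $\eta$ with $O(n)$ bits. The difficulty is to do this in far fewer than $L$ steps.

We may assume that $n$ is large. Our parameters are
\begin{equation}\label{eq:param}
\begin{gathered}
 m=\lceil n^{1/6}\rceil,\qquad s=2m+2,\qquad w=\lceil n^{1/12}\rceil,\\
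 k=\Theta(\sqrt n),\qquad \gamma=2^{-\Theta(n)},\qquad K,b=\Theta(n),
\end{gathered}
\end{equation}
with constants to be fixed in Section~\ref{sec:analysis}.

\paragraph*{Recording connections.}
The algorithm works in stages $j=0,1,\dots,J$. At stage $j$ we partition the plane into \emph{blocks} of $s^j\times s^j$ sites, \emph{cells} of $5\times5$ blocks, and \emph{tiles} of $s\times s$ cells. The tiles of one stage are the cells of the next. A \emph{plaquette} is any $2\times2$ square of cells. A \emph{window} is any rectangle of blocks with at most six blocks on each side, so every window lies in a plaquette.

The clusters of a rectangle are the components formed by the open bonds inside it. A cluster is \emph{long} if it meets two blocks that are neither equal nor adjacent. The \emph{symbol} of a plaquette records
\begin{itemize}
\item a numbered list of the long clusters of each window in the plaquette,
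\item the blocks that each of these clusters meets, and
\item for each pair of nested windows, which of these clusters contains which.
\end{itemize}
If some window has more than $k$ long clusters, the symbol is instead a failure mark $*$. It is also $*$ if some plaquette of the previous stage inside this one has symbol $*$. Positions within blocks are not recorded, so the number of possible symbols is $Q=2^{O(k\log k)}$ at every stage.

\begin{lemma}\label{lem:glue}
The clusters can be numbered so that the symbol of a plaquette at stage $j+1$ is computable in time $\poly(n)$ from the stage-$j$ symbols inside it.
\end{lemma}

\begin{proof}
Assume that none of these symbols is $*$. Let $U$ be a rectangle of stage-$j$ blocks in the plaquette. Form a graph whose nodes are the pairs $(V,X)$, where $V\subseteq U$ is a stage-$j$ window and $X$ is a long cluster of $V$. Link $(V,X)$ to $(V',X')$ if $V\subseteq V'$ and $X\subseteq X'$. The symbols determine this graph. We claim that its components correspond to the long clusters of $U$, each cluster being the union of its nodes.

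Linked nodes certainly lie in the same long cluster of $U$. Conversely, let $Y$ be such a cluster. For a site $z\in Y$, let $V_z$ be the part of $U$ within two blocks of the block of $z$, and let $X_z$ be the cluster of $z$ in $V_z$. Either $X_z=Y$, or $X_z$ reaches a block at distance two, so $X_z$ is long. If $zz'$ is an open bond in $Y$, then $V_z$ and $V_{z'}$ lie in a common window inside $U$, and one of its clusters contains both $X_z$ and $X_{z'}$. Hence all the nodes $(V_z,X_z)$ lie in one component. Now take any node $(V,X)$ with $X\subseteq Y$, and any $z\in X$. The cluster of $z$ in $V\cap V_z$ is long by the same argument, and it is linked to both $(V,X)$ and $(V_z,X_z)$. This proves the claim.

Apply the claim to each window $U$ of stage $j+1$. A cluster that is long at stage $j+1$ is long at stage $j$, and its nodes tell us which blocks it meets and which clusters contain it. At stage $0$ we number clusters in the lexicographic order of their first sites. Later we use their first nodes, ordering nodes by the corners of $V$ and then by the number of $X$. Thus the numbering depends only on the bonds in the window.
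\end{proof}

\paragraph*{Lists.}
At every stage the cells are independent, and their distributions have period two in both directions. At stage $0$ we make these distributions finite. We condition each site to hold at most $K$ points, and round each coordinate down to $b$ bits after the binary point.

At each later stage, a cell takes one of at most $N$ values, with probabilities that have $O(n)$ bits. Each value stands for an actual configuration of squares, which we never write out. We store only a table giving the symbol of a plaquette in terms of its four values and its position modulo two. To pass to the next stage, we replace the distribution of each tile by one supported on at most $N$ configurations. We then build the next table using Lemma~\ref{lem:glue}.

It is helpful to generate a set of cells by a sequence of random choices, one cell after another. For $j\ge1$, a cell is a single choice. For $j=0$ we go site by site, choosing the number of points and then the bits of each point in turn. A \emph{partial configuration} is the outcome of an initial segment of these choices, the remainder being left random. A set of $\poly(n)$ cells takes $\poly(n)$ choices, each with at most $N$ outcomes; we will have $N>K$.

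\paragraph*{Multiplying errors together.}
Let $u_1,u_2,\dots$ be independent \emph{layers}, meaning consecutive rows or concentric rings of cells. Prescribe the symbols of some plaquettes, and let $\chi_i(u_i,u_{i+1})$ be the indicator that those within layers $i$ and $i+1$ are as prescribed. For a value $v$ of layer $2i$, put
\[
 \alpha_v(u)=\chi_{2i-1}(u,v),\qquad \beta_v(u')=\chi_{2i}(v,u') .
\]
Given samples $v_1,\dots,v_r$ of that layer, define
\[
 G_i=\mathbb{E}_v\,\alpha_v\otimes\beta_v,\qquad
 G_i'=\frac1r\sum_{a=1}^r\alpha_{v_a}\otimes\beta_{v_a},
\]
where $(\alpha\otimes\beta)g=\alpha\langle\beta,g\rangle$. These are operators from the $L^2$ space of layer $2i+1$ to that of layer $2i-1$. Their kernels lie in $[0,1]$, so their norms are at most $1$. Writing $\Delta_i=G_i-G_i'$, we have the telescoping identity
\begin{equation}\label{eq:key}
\begin{split}
 G_1\cdots G_h={}&\sum_{i=1}^h G_1\cdots G_{i-1}\,G_i'\,\Delta_{i+1}\cdots\Delta_h\\
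 &+\Delta_1\cdots\Delta_h .
\end{split}
\end{equation}
Each term of the sum passes through one of only $r$ samples. The remainder, however, is the \emph{product} of $h$ sampling errors. Errors are made to multiply in a similar way in sparse grids~\cite{smolyak} and in space-bounded derandomization~\cite{akmpsv}.

We find good samples by Maurey's argument~\cite{pisier}, derandomized with conditional expectations. By a \emph{two-copy probability} we mean the probability of the prescribed symbols on layers $2i-1$ and $2i+1$ together with each of two independent copies of layer $2i$. One copy may be fixed, and the other may be partially specified.

\begin{lemma}\label{lem:sample}
Let $0<\delta<1$ and $r=\lceil2/\delta^2\rceil$. We can find samples with $\|\Delta_i\|\le\delta$ by evaluating $\poly(n,r,N)$ two-copy probabilities to accuracy $1/\poly(n,r)$.
\end{lemma}

\begin{proof}
We use the Hilbert--Schmidt norm, which bounds the operator norm. The operator $\phi_v=\alpha_v\otimes\beta_v-G_i$ has mean zero and norm at most $1$. Let $S$ be the sum of $\phi_v$ over the samples found so far. Then $\langle S,\phi_v\rangle$ has mean zero, and its expectation given a partial configuration of $v$ is a signed sum of $O(r)$ two-copy probabilities.

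Make the choices for the next sample one at a time, always taking the outcome with the smallest estimated expectation. At the stated accuracy this gives $\langle S,\phi_v\rangle\le1/2$, so $\|S\|^2$ grows by at most $2$. At the end, $\|\Delta_i\|\le\|S\|/r\le\sqrt{2/r}$.
\end{proof}

For $j\ge1$, a transfer matrix running along the layers computes a two-copy probability exactly. Its state consists of a bounded number of cells, so this takes time $\poly(n,N)$.

\paragraph*{Local probabilities.}
A \emph{local probability} is the probability of prescribed symbols in a rectangle of at most $3s\times3s$ independent cells. Some of the cells may be fixed, and one may be partially specified. A plain transfer matrix would take time $N^{O(s)}$, which is too slow for us.

\begin{lemma}\label{lem:local}
At stages $j\ge1$, a local probability can be computed to within $\gamma$ in time $N^{O(w)}2^{O(n/w)}$.
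\end{lemma}

\begin{proof}
Take the rows as layers, adding an unconstrained row if their number is even. The probability is $\langle1,G_1\cdots G_h1\rangle$ for some $h\le2s$. Apply Lemma~\ref{lem:sample} to each factor with $\delta=(\gamma/4s)^{1/w}$, so that $r=2^{O(n/w)}$.

Divide the factors into consecutive groups of $w$, leaving fewer than $w$ at the end. In each group, use~\eqref{eq:key} and drop the remainder. This changes each group by at most $\delta^w$ in norm, so it changes the answer by at most $(1+\delta^w)^{2s}-1\le\gamma$.

Substituting $\Delta_i=G_i-G_i'$ leaves a signed sum of at most $2^h$ products. In each product, every group contains a factor $G_i'$. Such a product can be evaluated by multiplying $r\times r$ matrices, indexed by the samples of successive factors $G'_i$, with a vector at each end. Every entry is a probability for a strip of $O(w)$ rows, bounded by fixed samples or by the edge of the rectangle. A transfer matrix whose state is one column of the strip computes it exactly, in time $N^{O(w)}\poly(n)$. Finally, $h=O(n/w)$.
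\end{proof}

At stage $0$ the cells have too many values for this method. Here we use the shape of the objects: whether aligned squares overlap depends only on the order of their coordinates. The interpolation below is the one familiar from order polynomials~\cite{stanley}.

\begin{lemma}\label{lem:squares}
Consider $D$ independent sites at stage $0$, possibly including copies of the same site. Suppose that each is fixed or random, except that one may be partially specified. The joint distribution of any $O(D)$ bonds among them can be computed to within $(DK)^22^{-b}$ in total variation, in time $(bDK)^{O(D)}$.
\end{lemma}

\begin{proof}
Enumerate the numbers of points at the sites. For site percolation this finishes the job. For squares, let $(x,y)$ and $(x',y')$ be the fractional parts of two centers, at sites $z$ and $z+(d,e)$, where $d,e\in\{-1,0,1\}$. The squares overlap exactly when
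\begin{align*}
 &d=0\ \text{ or }\ d(x-x')>0,\quad\text{and}\\
 &e=0\ \text{ or }\ e(y-y')>0 .
\end{align*}

On each axis, mark all the fixed coordinates. If some point has only part of its bits specified, also mark the ends of its allowed range. Each random coordinate then falls, with known probabilities, on a mark or in one of $O(DK)$ gaps, and it is uniform within a gap.

Replace each gap by $\sigma$ equally likely values. If $t$ coordinates fall in a gap, they form a given order pattern with $t'$ distinct values with probability $\binom{\sigma}{t'}\sigma^{-t}$. So the probability of each bond configuration is a polynomial in $1/\sigma$ of degree at most $2DK$. We find its value at $1/\sigma=0$ by interpolating from $\sigma=1,\dots,2DK+1$.

This value corresponds to a uniformly random order in each gap, with no ties. It can be coupled to agree with our model unless two random coordinates tie. In any pair of random points at least one is uniform on the whole site, so a tie has probability at most $(DK)^22^{-b}$.

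It remains to solve the problem for each $\sigma$, where the coordinates take only $O(D^2K^2)$ values. Sweep through the values of $x$ in increasing order, placing the points that have each value. For each site, remember how many random points have been placed, and the least and greatest $y$ among all its points so far. Remember also whether the partially specified point has been placed, and which bonds have opened.

A bond with $d=1$ opens when a new point at $z$ overlaps a strictly earlier point at $z+(d,e)$. The extreme values of $y$ decide whether this happens. The case $d=-1$ is symmetric, and a bond with $d=0$ is decided by the final extremes. At each step the number of new points at a site is binomial, and their extremes are those of independent variables with a known distribution. There are $(DK)^{O(D)}$ states, and all the numbers involved are rationals with $\poly(b,D,K)$ bits.
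\end{proof}

Stage-$0$ symbols are functions of the bonds. Taking $D=O(s^2)$ and $b$ a large enough multiple of $n$, we obtain both local and two-copy probabilities to within $\gamma$, in time $2^{O(n^{1/3}\log n)}$.

\paragraph*{Pruning the lists.}
We come now to the main step. Identity~\eqref{eq:key} shows that a tile affects its surroundings almost entirely through a small number of test functions. We preserve their means using Carath\'eodory's theorem, as in the recombination method of Litterer and Lyons~\cite{litterer}.

\begin{lemma}\label{lem:prune}
There is an $N=2^{O(n^{5/6}\log n)}$, the same at every stage, with the following property. We can replace the tiles by independent ones, with period two and with at most $N$ values each, so that in any region made of $T$ tiles the joint distribution of the current symbols changes by at most $2^{o(n)}\gamma T$ in total variation. This takes $N^{O(1)}$ steps and $N^{O(1)}$ evaluations of local and two-copy probabilities.
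\end{lemma}

\begin{proof}
Color the tiles with four colors according to their position modulo two, and treat the colors in turn. Tiles of earlier colors already have their lists, say of length at most $N'$. The other tiles still consist of independent cells. Tiles of the current color all have the same surroundings, and no two are adjacent. So we can design one list for them, and bound the error by replacing them one at a time. Replacements outside the region do not affect the symbols inside it.

Fix a tile. Its eight neighbors form $s=2m+2$ concentric rings of cells $u_1,\dots,u_s$. Let $\xi$ be the values of those neighbors that have earlier colors. Given $\xi$, the rings are independent, and we use them as layers.

Condition on $\xi$, on $u_s$, and on everything outside these nine tiles. This fixes the symbol of every plaquette not contained in them. Let $\tau$ be an assignment of symbols to the plaquettes that are contained in them; there are at most $Q^{9s^2}$ such assignments. If the central tile has partial configuration $x$, the conditional probability of $\tau$ is
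\begin{equation}\label{eq:cond}
 \langle f_x,\,G_1\cdots G_m\,g\rangle .
\end{equation}
Here $f_x(u_1)$ is the probability that the plaquettes within the tile and the first ring agree with $\tau$, and $g=\chi_{2m+1}(\,\cdot\,,u_s)$. Both functions take values in $[0,1]$.

For each $\xi$, $\tau$ and $i\le m$, apply Lemma~\ref{lem:sample} with $\delta=\gamma^{1/m}$, so that $r=2^{O(n/m)}$. For each sample $v$ of ring $2i$, define the \emph{test}
\begin{equation}\label{eq:test}
 x\mapsto\langle f_x,\,G_1\cdots G_{i-1}\,\alpha_v\rangle .
\end{equation}
This is a local probability, namely that of agreeing with $\tau$ out to ring $2i$ when this ring is fixed to $v$. It does not depend on the random part of $u_s$, or on anything further out. The number of tests is at most
\[
 H=(N')^8\,Q^{9s^2}mr .
\]

We build the list by maintaining a distribution $\nu$ on partial configurations of the tile, starting with the empty one. In each round we extend every incomplete configuration by one choice, in all possible ways and with the corresponding weights. This does not change the distribution of the tile.

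Next we compute every test on every configuration, to $O(n)$ bits and to within $O(\gamma)$. By Carath\'eodory's theorem there is a distribution $\nu'$ on at most $H+1$ of the configurations that gives each computed test the same mean as $\nu$ does. It is a vertex of a polytope, so linear programming finds it in polynomial time. We replace $\nu$ by $\nu'$, and round the weights to $O(n)$ bits at a further cost of $\gamma$ in total variation. After $\poly(n)$ rounds, all the configurations are complete.

To bound the error of a round, let $F=\sum_x(\nu(x)-\nu'(x))f_x$, so that $\|F\|\le2$. Since the computed tests have equal means,
\[
 |\langle F,\,G_1\cdots G_{i-1}\,\alpha_v\rangle|=O(\gamma)
\]
for every $i$ and every sample $v$. Now insert~\eqref{eq:key} into~\eqref{eq:cond}. The $i$th term of the sum is an average of these quantities, each multiplied by $\langle\beta_v,\Delta_{i+1}\cdots\Delta_mg\rangle$, which has absolute value at most $1$. Therefore
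\[
 |\langle F,\,G_1\cdots G_m\,g\rangle|\le O(m\gamma)+2\delta^m=O(m\gamma).
\]
Sum this over $\tau$, average over the conditioning, and sum over the rounds. The total error for one tile is at most $\poly(n)\,Q^{9s^2}\gamma$. By~\eqref{eq:param},
\[
 \log Q^{9s^2}=O(n^{5/6}\log n),\qquad \log r=O(n^{5/6}),
\]
so this error is $2^{o(n)}\gamma$.

Finally, we start with $N'=1$ and replace $N'$ by $H+1$ once for each of the four colors. This gives $N=(Q^{9s^2}mr)^{O(1)}$. The number of values that the cells had at the start of the stage plays no part in this bound.
\end{proof}

After $J$ stages a block has side $L=s^J$, and a cell is exactly the square in the definition of $A_L$. Fix a plaquette $\Lambda$ of stage $J$ and one of its cells. Summing over the at most $N^4$ values of $\Lambda$, we compute the probability $\tilde P$ that its symbol either is $*$ or shows that $A_L$ occurs in that cell. This is the output of one run.

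\section{Analysis and Results}\label{sec:analysis}

We still have to show that $L=2^{O(n)}$ is large enough, and that the symbol $*$ is rare. Both facts follow by standard methods from a bound on crossing probabilities. We include proofs that cover both of our models. We use the FKG inequality and Russo's formula for Poisson processes~\cite{meester,last}, and write $B_h$ for a box of sites of radius $h$.

\begin{lemma}\label{lem:arm}
For $\eta\le\eta_c$ and $h\ge3$, the probability that an open path leads from $B_h$ out of the concentric box $B_{4h}$ is at most $1-c$.
\end{lemma}

\begin{proof}
K\"ohler-Schindler and Tassion~\cite[Theorem 1]{kst} proved that there is an increasing homeomorphism $\psi$ of $[0,1]$ with the following property. Take any positively associated bond percolation on $\Z^2$ that is invariant under the symmetries of the lattice. If a $6h\times2h$ rectangle is crossed the short way with probability $q$, then it is crossed the long way with probability at least $\psi(q)$.

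This applies directly to the open bonds of site percolation. For squares, apply it to those edges of a fine grid that are covered by the squares, and let the mesh tend to zero. Since the covered set is open, we obtain the same inequality for crossings by that set.

Suppose that $q$ were close enough to $1$ at $\eta_c$, for some $h$. Long crossings would then have probability close to $1$ at $\eta_c$, and by continuity at some smaller $\eta$. Joining them with crossings of $2h\times2h$ squares gives a finitely dependent process of high density, which percolates~\cite{lss}. This contradicts the definition of $\eta_c$. So $q\le1-c$ for all $h$ and all $\eta\le\eta_c$.

A path from $B_h$ out of $B_{4h}$ gives a short crossing of one of four surrounding rectangles of size $6(h+1)\times2(h+1)$. By the FKG inequality, with probability at least $c^4$ none of them is crossed.
\end{proof}

The next lemma combines the usual finite-size criterion with the decision-tree approach to sharp thresholds~\cite{drt}.

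\begin{lemma}\label{lem:window}
Let $c_0=9^{-81}$. If $\eta\ge\eta_c$, then $P_\eta(A_L)\ge c_0$ for all $L$. If $\eta\le\eta_c-2^{-n}$ and $L\ge2^{Cn}$, then $P_\eta(A_L)\le c_0/8$.
\end{lemma}

\begin{proof}
Call an $L\times L$ block good if the translate of $A_L$ centered on it occurs. An infinite cluster gives an infinite self-avoiding path of adjacent good blocks. There are at most $8^t$ paths of $t$ blocks from a given block. Each contains at least $t/81$ blocks whose $5\times5$ neighborhoods are disjoint. So if $P_\eta(A_L)<c_0$, there is almost surely no infinite cluster. By continuity the same is true at a slightly larger intensity, and hence $\eta<\eta_c$.

For the second claim, let $0<\eta\le\eta_c$ and write $P=P_\eta(A_L)$. We use the OSSS inequality~\cite{osss}, in the form for general product spaces given in~\cite{drt}. If a randomized procedure decides $A_L$ and inspects each site with probability at most $\rho$, then
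\[
 P(1-P)\le\rho\sum_z I_z ,
\]
where $I_z$ is the probability that resampling site $z$ changes whether $A_L$ occurs.

Choose $d$ uniformly from $1,\dots,L$. Inspect the sites at distance $d$ from the central block, and explore their clusters within the $5L\times5L$ square. This decides $A_L$. A site at distance $t\ge2$ from this contour is inspected only if one of its neighbors is connected to the contour. Applying Lemma~\ref{lem:arm} to disjoint annuli bounds the probability of this by $Ct^{-c}$. Averaging over $d$ gives $\rho\le CL^{-c}$.

Let $q_z(t)$ be the probability of $A_L$ when the intensity at site $z$ alone is changed to $t$. Since $A_L$ is increasing, $I_z\le2(q_z(\eta)-q_z(0))$. By Russo's formula, $q_z'(t)$ is the probability that adding a uniform point at $z$ creates $A_L$. For $t\le\eta$, the Poisson process of intensity $t$ on one site has density at most $\e^\eta$ with respect to that of intensity $\eta$. Hence $q_z'(t)\le\e^\eta q_z'(\eta)$, and $\sum_zI_z\le2\eta\e^\eta\,dP/d\eta$. It follows that
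\[
 \frac{d}{d\eta}\log\frac{P}{1-P}\ge cL^{c} .
\]

Cover the central block by a bounded number of boxes of radius $\lfloor L/4\rfloor$ centered in it. Lemma~\ref{lem:arm} and the FKG inequality give $P\le1-c$ at $\eta_c$. Integrating down from $\eta_c$, we find $P\le C\exp(-c\,2^{-n}L^c)$ for $\eta\le\eta_c-2^{-n}$, which proves the claim.
\end{proof}

We also need a version of Aizenman's bound on the number of spanning clusters~\cite{aizenman}. The square in the exponent is what allows $k$ to be as small as $\sqrt n$.

\begin{lemma}\label{lem:count}
For $\eta\le\eta_c$, and at any stage, a given window has more than $k$ long clusters with probability at most $C\e^{-ck^2}$.
\end{lemma}

\begin{proof}
First consider a strip of sites of thickness $h\ge30$ and length at most $ah$, where $a\ge1$. Let $X$ be the maximum number of site-disjoint open paths that cross it the short way. Cover its middle line by $O(a)$ disjoint boxes of radius $h'=\lfloor h/10\rfloor$. Let $Y_i$ be the maximum number of site-disjoint open paths from the $i$th box out of the concentric box of radius $4h'$. Then $X\le\sum_iY_i$.

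The BK inequality for Poisson processes~\cite{vdb} says that increasing events occur disjointly with probability at most the product of their probabilities. With Lemma~\ref{lem:arm}, it gives $P_\eta(Y_i\ge t)\le(1-c)^t$. The $Y_i$ split into five classes, each consisting of independent variables. By H\"older's inequality there is a constant $\theta>0$ such that
\begin{equation}\label{eq:mgf}
 \mathbb{E}\,\e^{\theta X}\le\e^{Ca} .
\end{equation}

Now let the blocks have side $\ell$. Every long cluster of a window crosses one of its at most eight interior rows and columns of blocks. So if there are more than $k$ long clusters, some strip of thickness $\ell$ and length at most $6\ell$ has $k/8$ disjoint crossings. This is impossible unless $\ell\ge k/48$.

In that case, take $t=\lfloor c'k\rfloor$ disjoint substrips of thickness $\lfloor\ell/t\rfloor$, where $c'$ is a small constant. Their thickness is at least $30$, and we can take $a=12t$ in~\eqref{eq:mgf}. Each must have $k/8$ disjoint crossings, which has probability at most $\e^{12Ct-\theta k/8}\le\e^{-\theta k/16}$. The substrips are independent, so we obtain the bound $8\e^{-\theta kt/16}$.
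\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We fix the constants in~\eqref{eq:param} in order. They depend only on the model, and they are built into the algorithm, along with an upper bound on $\eta_c$.

Let $J$ be the least integer for which $L=s^J$ is large enough for Lemma~\ref{lem:window}. Then $L=2^{O(n)}$ and $J=O(n)$. Over all stages, the final plaquette $\Lambda$ contains $O(L^2)$ windows and tiles. By Lemma~\ref{lem:count}, we can choose $k=\Theta(\sqrt n)$ so that in the true model, for $\eta\le\eta_c$, the symbol of $\Lambda$ is $*$ with probability at most $c_0/8$.

By Lemma~\ref{lem:glue}, the symbols in $\Lambda$ at each stage are functions of those at the previous stage. Applying a function cannot increase total variation distance, so the errors in Lemma~\ref{lem:prune} simply add. Their sum is at most $2^{o(n)}\gamma L^2$, which is less than $c_0/16$ for a suitable $\gamma=2^{-\Theta(n)}$.

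The discretization at stage $0$ changes a bond only if a site holds more than $K$ points, or if two points at adjacent sites receive the same rounded fractional coordinate. For suitable $K,b=\Theta(n)$, this happens somewhere in $\Lambda$ with probability less than $c_0/16$. We also take $b$ large enough that Lemma~\ref{lem:squares} has accuracy $\gamma$.

Thus $\tilde P$ is within $c_0/8$ of the true probability that $A_L$ occurs or the symbol of $\Lambda$ is $*$. By Lemma~\ref{lem:window},
\begin{align*}
 \tilde P&\ge7c_0/8 &&\text{if }\eta\ge\eta_c,\\
 \tilde P&\le3c_0/8 &&\text{if }\eta\le\eta_c-2^{-n}.
\end{align*}
So $\tilde P<c_0/2$ proves that $\eta_c>\eta$, while $\tilde P\ge c_0/2$ proves that $\eta_c<\eta+2^{-n}$. Bisection with $O(n)$ runs confines $\eta_c$ to an interval of length $2^{1-n}$. Increasing $n$ by a constant gives the stated accuracy, both for $\eta_c^\Box$ and, on the lattice, for $p_c=1-\e^{-\eta_c}$.

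Each run has $O(n)$ stages. Each stage, including the construction of the next table, takes $N^{O(1)}$ steps and evaluations of probabilities. By Lemmas~\ref{lem:local} and~\ref{lem:squares}, the total time is
\[
 N^{O(w)}\,2^{O(n/w)}=2^{O(n^{11/12}\log n)} . \qedhere
\]
\end{proof}

\section{Conclusions}

We have shown that the thresholds of aligned squares and of square-lattice site percolation can be computed deterministically, with a proven error bound, in time subexponential in the number of digits. The $\eps^{-2}$ cost of Monte Carlo estimates is therefore not inherent in the problem. Two facts make this possible. Few long clusters pass through a region of any size, and the sampling errors of successive layers can be made to multiply.

We have not tried to optimize the exponent $11/12$, and our constants are far too large for the algorithm to compete with simulations at present precisions. The problem also remains open for disks, rotated squares and sticks. Their overlaps are not determined by the order of the coordinates, so one would need at least a replacement for Lemma~\ref{lem:squares}. Finally, it would be interesting to know whether $n$ digits of any of these thresholds can be computed in time polynomial in $n$.

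\end{document}
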